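\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title[Generic growth rates of eigenfunctions]{$L^p$ growth rates of Laplace eigenfunctions for generic metrics with an elliptic closed geodesic}
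\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the bound $o(\lambda^{(n-1)/2})$ of Sogge and Zelditch for the sup norms of eigenfunctions of a Baire generic metric is optimal on every closed manifold: it holds with no prescribed rate. For a generic metric with an elliptic closed geodesic, we also find all growth exponents of the $L^p$ norms, $1\le p\le\infty$, and prove that the Weyl law has no power saving. The main tools are stationary phase for a family of closed rays that focus at a point, and a closing lemma that turns quasimodes into eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a closed connected manifold of dimension $n\ge2$, and give the space of smooth Riemannian metrics on $M$ the $C^\infty$ topology. We study the eigenfunctions
\[
-\Delta_g u_\lambda=\lambda^2u_\lambda,\qquad \norm{u_\lambda}_{L^2(M)}=1,
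\]
and call $\lambda$ the frequency. A closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has $2(n-1)$ distinct eigenvalues on the unit circle. Let $\U$ be the open set of metrics that have such a geodesic. It is nonempty for every $M$: on a solid torus inside a coordinate ball, take $(1-\sum c_j^2y_j^2)\,dt^2+|dy|^2$ with $t\in\R/\Z$ and $0<c_1<\dots<c_{n-1}<\pi$. A property holds for \emph{generic} $g\in\U$ if it holds on a countable intersection of open dense subsets of $\U$.

\begin{theorem}\label{thm:sup}
Let $\vartheta(\lambda)$ be any positive function tending to $0$ as $\lambda\to\infty$. For generic $g\in\U$ there is a sequence of eigenfunctions, with $\lambda\to\infty$, such that
\[
\norm{u_\lambda}_{L^\infty(M)}\ge\vartheta(\lambda)\,\lambda^{(n-1)/2}.
\]
\end{theorem}

\begin{remark*}
The bound $O(\lambda^{(n-1)/2})$ holds for every metric \cite{Hormander}. Sogge and Zelditch \cite[Theorem 1.4]{SZ} improved it to $o(\lambda^{(n-1)/2})$ for a generic metric on any closed manifold. This left the question whether a generic metric gains a power of $\lambda$, or at least a logarithm. Theorem \ref{thm:sup} answers it negatively on every manifold. Some hypothesis on $g$ is necessary, because negatively curved metrics gain a factor $(\log\lambda)^{-1/2}$ \cite{Berard}. Our results concern Baire category only. They do not exclude a gain for almost every metric in a measure-theoretic sense.
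\end{remark*}

\subsection{The set of growth exponents}

The following sets were introduced by Sarnak \cite{Sarnak} for $p=\infty$ and studied for all $p$ by Cheng \cite{Cheng}. Our exponents are twice those of \cite{Cheng}, where $\lambda$ denotes the eigenvalue.

\begin{definition*}
For $1\le p\le\infty$, let $E^p(M,g)$ be the set of limit points of $\log\norm{u_\lambda}_{L^p(M)}/\log\lambda$ as $\lambda\to\infty$. Put
\[
\sigma(p)=
\begin{cases}
\dfrac{n-1}2\Big(\dfrac12-\dfrac1p\Big),&1\le p\le p_n,\\[8pt]
\dfrac{n-1}2-\dfrac np,&p_n\le p\le\infty,
\end{cases}
\qquad p_n=\frac{2(n+1)}{n-1}.
\]
\end{definition*}

Sogge's estimates confine $E^p(M,g)$ to the interval between $0$ and $\sigma(p)$. Generically there is no other restriction.

\begin{theorem}\label{thm:exponents}
For generic $g\in\U$ the following hold.
\begin{enumerate}
\item[(i)] $E^p(M,g)=[\sigma(p),0]$ for all $1\le p\le2$, and $E^p(M,g)=[0,\sigma(p)]$ for all $2\le p\le\infty$.
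\item[(ii)] For every $\eps>0$ there are arbitrarily large $\lambda$ such that $(\lambda-\lambda^{-1},\lambda+\lambda^{-1})$ contains more than $\lambda^{n-1-\eps}$ frequencies, counted with multiplicity.
\end{enumerate}
\end{theorem}

Write the number of frequencies up to $\lambda$ as $c_n\operatorname{Vol}(M,g)\lambda^n+R_g(\lambda)$, where $c_n$ is Weyl's constant.

\begin{corollary}\label{cor:weyl}
For generic $g\in\U$ there is no $\eps>0$ with $R_g(\lambda)=O(\lambda^{n-1-\eps})$.
\end{corollary}

\begin{proof}
We may assume $\eps<1$. The main term varies by $O(\lambda^{n-2})$ over the interval in Theorem \ref{thm:exponents}(ii). Such a bound would therefore leave only $O(\lambda^{n-1-\eps})$ frequencies in that interval. This contradicts (ii) with $\eps/2$.
\end{proof}

\begin{remark*}
On a closed surface, the metrics that are Anosov or have an elliptic closed geodesic are $C^2$-dense \cite{CM}. In particular, $\U$ is $C^2$-dense among all metrics on the two-sphere and on the two-torus.
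\end{remark*}

\subsection{Related work}

Our results may be compared with Cheng's analysis of the disk \cite{Cheng}. There, stationary phase reads off the size of an eigenfunction from the turning point of its Bessel factor, that is, from the caustic of its family of rays. An interior circular caustic gives the exponent $1/6$, a caustic collapsed to the centre gives $1/2$, and the intermediate regimes fill out $E^\infty=[1/6,1/2]$. A collapsed caustic also appears in our construction. Near an elliptic geodesic, a small change of metric lets us prescribe the caustic, and we choose it to contain a perfect focus. Cheng also points out that the disk has no large eigenspaces in which cancellation could occur. We create large approximate eigenspaces, and these supply all the other exponents, down to $0$.

Sogge and Zelditch \cite{SZ} showed that maximal growth requires a point with a set of geodesic loops of positive measure. Similarly, $R_g(\lambda)=o(\lambda^{n-1})$ when the closed geodesics have measure zero \cite{DG}, which is the generic case. Canzani and Galkowski \cite{CG} obtained a logarithmic gain in the Weyl law for predominant metrics, a notion modelled on full measure. Power gains for spectral projectors are known on parts of some integrable surfaces \cite{CC}. On round spheres, the high multiplicity permits eigenbases of maximal growth \cite{Han} and, for $n\ge3$, uniformly bounded eigenbases \cite{HWZZ}. We know of no earlier determination of $E^\infty$ for the generic metric in an open set.

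Elliptic geodesics carry Gaussian beam quasimodes \cite{Ralston}, whose sup norm is only of order $\lambda^{(n-1)/4}$. Moreover, quasimodes need not be close to eigenfunctions \cite{Arnold}. Gomes and Hassell \cite{GH} overcame the second difficulty for almost every member of certain families of two-dimensional KAM systems. Our Proposition \ref{prop:closing} applies to every sufficiently accurate quasimode and assumes no spectral gap. It is a general form of the ``flea on the elephant'' phenomenon for double wells \cite{Simon}, and it varies a coupling constant in the manner of Wegner \cite{Wegner}.

Several other ingredients are borrowed. The control of jets of Poincar\'e maps in Section \ref{sec:jets} follows Klingenberg and Takens \cite{KT}. For area-preserving maps, very degenerate periodic orbits are known to appear after small perturbations near elliptic points \cite{GTS,GT}. Asaoka \cite{Asaoka} used degenerate orbits and Baire's theorem to exclude growth rates for the number of periodic points. We give a direct construction for geodesic flows in all dimensions. The gluing of geodesic fields in Lemma \ref{lem:focus} is in the spirit of Gluck and Singer \cite{GS}. Section \ref{sec:clusters} adapts the averaging method of Weinstein \cite{Weinstein} and Colin de Verdi\`ere \cite{CdV}.

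\subsection*{Notation and conventions}

We put $m=n-1$ and $\norm{\cdot}_p=\norm{\cdot}_{L^p(M)}$. Constants $c,C>0$ do not depend on $\lambda$, and $X\asymp Y$ means $cY\le X\le CY$. Potentials are real and smooth. To prove that a set of smooth metrics is dense, it suffices to prove that it is $C^r$-dense for every $r$. We use the semiclassical calculus, including Egorov's theorem for bounded times in the symbol classes $S_\delta$, $\delta<1/2$, as in \cite{Zworski}.

If $|q|\le C\lambda^2$ and $1\le p\le\infty$, interior elliptic estimates on balls of radius $\lambda^{-1}$ give
\begin{equation}\label{eq:elliptic}
\norm{f}_\infty+\lambda^{-1}\norm{\nabla f}_\infty\le C\big(\lambda^{n/p}\norm f_p+\lambda^{-2}\norm{(-\Delta+q)f}_\infty\big).
\end{equation}

\section{Perturbations of geodesics and quasimodes}

\subsection{Jets of the Poincar\'e map}\label{sec:jets}

A prime closed geodesic $\gamma$ has finitely many self-intersections. Hence it contains a \emph{free arc}, by which we mean a compact arc whose points are visited once per period. Take Fermi coordinates $(t,y)\in[0,t_0]\times\R^m$ along this arc, with dual variables $(\tau,\eta)$, and put $z=(y,\eta)$. Near $\gamma$ the unit cosphere bundle is $\{\tau+a(t,z)=0\}$. Geodesics, parametrized by $t$, are the trajectories of the Hamiltonian
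\begin{equation}\label{eq:a}
a(t,z)=-1+\tfrac12|\eta|^2+\tfrac12\langle A(t)y,y\rangle+O(|z|^3).
\end{equation}
Let $P$ be the Poincar\'e map of the section $\{t=0\}$. Let $Y(t)z$ be the solution of the Jacobi equation $y''+Ay=0$ with initial data $z$.

Suppose that $W(t,y)$ is supported near the interior of the arc. Replacing $g$ by $(1-2W)g$ replaces $a$ by a smooth function of $(t,z,W)$ of the form
\begin{equation}\label{eq:aW}
a+W+O(|z||W|+W^2).
\end{equation}
If, near the arc, $W$ is a homogeneous polynomial of degree $k\ge2$ in $y$, then $\gamma$ remains a geodesic and \eqref{eq:a} keeps its form in the same coordinates. By variation of constants, to first order in $W$ the map $P$ is composed on the right with the time-one map of the Hamiltonian
\begin{equation}\label{eq:variation}
\int_0^{t_0}W(t,Y(t)z)\,dt+O(|z|^{k+1}).
\end{equation}
For $k\ge3$ this describes the change of the $(k-1)$-jet of $P$ exactly.

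We call the arc \emph{$K$-general} if the functions $\pi(Y(t)z)$, where $0<t<t_0$ and $\pi$ is a polynomial of degree at most $K$, span all polynomials in $z$ of degree at most $K$. Finitely many values of $t$ then suffice, so the condition is open. On such an arc, the integral in \eqref{eq:variation} can be any homogeneous polynomial of degree $k\le K$.

\begin{lemma}\label{lem:general}
For every $K$, a free arc can be made $K$-general by a $C^\infty$-small perturbation $W$ that is quadratic in $y$ near the arc.
\end{lemma}

\begin{proof}
The linear forms $\langle v,Y(t)z\rangle$ are the symplectic pairings of $z$ with the elements of the Lagrangian subspace $\ker Y(t)$. Powers of linear forms span all polynomials. By duality, it is enough that no nonzero polynomial of degree at most $K$ vanish on every $\ker Y(t)$.

Suppose that $t_1<\dots<t_j$ have been chosen, and that such a polynomial $\pi\ne0$ vanishes on the corresponding kernels. Choose $t_{j+1}\in(t_j,t_0)$, a nonzero Jacobi field $y_0$ with $y_0(t_{j+1})=0$, and a compact interval $J\subset(t_j,t_{j+1})$ on which $y_0\ne0$. Take $z$ close to the initial data of $y_0$, with $\pi(z)\ne0$. With a fixed cutoff, form a function $y$ that equals $Y(t)z$ before $J$ and $y_0$ after $J$. Then $e=y''+Ay$ is small and supported in $J$. Adding to $A$ the small symmetric matrix
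\[
-\frac{ey^T+ye^T}{|y|^2}+\frac{\langle e,y\rangle\,yy^T}{|y|^4}
\]
makes $y$ a Jacobi field. The earlier kernels are unchanged, and now $z\in\ker Y(t_{j+1})$. The space of polynomials vanishing on all the chosen kernels has become smaller, so the process terminates.
\end{proof}

\subsection{Flat geodesics}

For $V\in C^\infty(M)$ and $z$ in the Poincar\'e section, let $\mathcal RV(z)$ be the integral of $V$ along the geodesic from $z$ to $P(z)$. We call a prime closed geodesic \emph{$K$-flat} if
\begin{enumerate}
\item[(a)] $P=P_0+O(|z|^{K+1})$, where $P_0$ is a symplectic germ with $P_0^\nu=\id$ for some $\nu\ge1$;
\item[(b)] every $K$-jet of a function at $z=0$ is the jet of some $\mathcal RV$.
\end{enumerate}

\begin{proposition}\label{prop:flat}
For every $K$, the metrics with a $K$-flat closed geodesic are dense in $\U$.
\end{proposition}

\begin{proof}
Fix $r\ge4$ and assume $K\ge3$. Start from a prime elliptic geodesic. By Lemma \ref{lem:general} we may assume that it has a $(K+1)$-general free arc.

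\emph{Step 1: normal form.} In suitable linear symplectic coordinates, $DP(0)$ is the time-one map $R_\omega$ of $2\pi\omega\cdot I$, where $I=(I_1,\dots,I_m)$ are the usual quadratic actions. By \eqref{eq:variation} with $k=2$ and the implicit function theorem, all nearby $R_\omega$ are realized by a smooth family of metrics $g_\omega$. We may therefore assume that $g=g_{\omega_0}$, where $\omega_0\in\mathbb Q^m$ and $k\cdot\omega_0\notin\Z$ for all $k\in\Z^m$ with $0<\sum|k_j|\le r+1$.

The Birkhoff normal form theorem gives symplectic germs $\Theta_\omega=\id+O(|z|^2)$ and polynomials $b_\omega(I)=2\pi\omega\cdot I+O(|I|^2)$, smooth in $\omega$ near $\omega_0$, such that
\begin{equation}\label{eq:birkhoff}
P_\omega=F_\omega+O(|z|^{r+1}).
\end{equation}
Here $\Theta_\omega^{-1}F_\omega\Theta_\omega$ is the time-one map of $b_\omega(I)$. By \eqref{eq:variation} with $k=4$, we can add any small multiple of $|I|^2$ to the quadratic part of $b_{\omega_0}$. After doing so and forming the family $g_\omega$ again, we may assume that the Hessian of $b_{\omega_0}$ at $0$ is invertible.

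\emph{Step 2: a target of finite order.} Let $q$ be the order of $R=R_{\omega_0}$, and fix $Z_0$ with all $I_j(Z_0)>0$. The points $R^lZ_0$, $0\le l<q$, are distinct. For small $\delta>0$, solve
\[
\nabla b_\omega(I_\delta)=2\pi\omega_0,\qquad I_\delta=\delta^2I(Z_0),
\]
for $\omega=\omega(\delta)=\omega_0+O(\delta^2)$. Then $F_\omega^q$ fixes $z_\delta=\Theta_\omega(\delta Z_0)$. In action-angle coordinates, its germ at $z_\delta$ is the time-one map of $q(b_\omega(I)-2\pi\omega_0\cdot I)$.

This function of $I$ has a nondegenerate critical point at $I_\delta$. By the Morse lemma it equals a constant plus $\frac12\sum\pm J_j^2$ in new coordinates $J=J(I)$. Extend these by the cotangent lift to symplectic coordinates $(X,J)$ centred at $z_\delta$. The time-one map of
\[
\frac12\sum_j\pm\big(J_j^2+(2\pi/\nu)^2X_j^2\big)
\]
has order $\nu$, and it converges to the germ of $F_\omega^q$ as $\nu\to\infty$. Thus, for each $\delta$, the $K$-jet of $F^q_\omega$ at $z_\delta$ is a limit of jets of symplectic germs of finite order fixing $z_\delta$.

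\emph{Step 3: reaching the target.} The Jacobi fields $Y(t)(R^lZ_0-Z_0)$, $0<l<q$, have finitely many zeros. Choose the times $t_i$ that witness generality away from these zeros. Consider functions $v(t,y)=\beta(t)\chi(y)\pi(y)$, where $\beta$ approximates the point mass at $t_i$, $\chi$ is a cutoff near $Y(t_i)Z_0$, and $\pi$ is a polynomial. They provide a finite-dimensional space $\mathcal W$ with two properties. Each $v\in\mathcal W$ vanishes near the curves $y=Y(t)R^lZ_0$, $0<l<q$, and the functions
\begin{equation}\label{eq:onto}
Z\longmapsto\int v(t,Y(t)Z)\,dt,\qquad v\in\mathcal W,
\end{equation}
realize all $(K+1)$-jets at $Z_0$.

Perturb $g_{\omega(\delta)}$ by $W=\delta^2v(t,y/\delta)$. Let $G_{\delta,v}$ be the $q$-th iterate of the resulting Poincar\'e map, written in the variable $Z=z/\delta$. By \eqref{eq:a} and \eqref{eq:aW}, it is smooth in $(\delta,v,Z)$ up to $\delta=0$. We have $G_{0,0}=\id$. Near $Z_0$, the derivative of $G_{0,v}$ at $v=0$ is the Hamiltonian field of \eqref{eq:onto}.

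Since $z_\delta/\delta\to Z_0$, the map that sends $v$ to the $K$-jet of $G_{\delta,v}$ at $z_\delta/\delta$, including its value, is a submersion to the manifold of symplectic $K$-jets. This holds uniformly for small $\delta$ and $v$. By \eqref{eq:birkhoff} and Step 2, the jet of $G_{\delta,0}$ is within $O(\delta^r)$ of the jet of a germ of finite order fixing $z_\delta/\delta$. So that jet is attained by some $v=O(\delta^r)$, and then $\norm W_{C^r}=O(\delta^2)$.

The new metric has a prime closed geodesic through $z_\delta$ that follows the original one $q$ times and satisfies (a). For $V=v'(t,y/\delta)$ with $v'\in\mathcal W$, the function $\mathcal RV(\delta Z)$ of this geodesic converges smoothly near $Z_0$ to \eqref{eq:onto}, with $v'$ in place of $v$. Hence (b) holds for small $\delta$.
\end{proof}

We shall also use the standard identity
\begin{equation}\label{eq:return}
dT_\nu=(P^\nu)^*\alpha-\alpha,
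\end{equation}
where $T_\nu$ is the $\nu$-th return time and $\alpha$ is the restriction of $\xi\,dx$ to the section. It holds on the unit level of any Hamiltonian that is homogeneous of degree one.

\subsection{From quasimodes to eigenfunctions}

At a fixed frequency, a potential can be absorbed into the metric.

\begin{lemma}\label{lem:conformal}
Let $s>n/2$ and $\lambda\ge1$, and suppose that $\lambda^{-2}\norm V_{H^s}$ is sufficiently small. Then there is a smooth $\phi$ with $\norm\phi_{H^s}\le C\lambda^{-2}\norm V_{H^s}$ and
\[
-\Delta_{e^{2\phi}g}-\lambda^2=e^{-(n+2)\phi/2}(-\Delta_g+V-\lambda^2)\,e^{(n-2)\phi/2}.
\]
The constants are locally uniform in $g$.
\end{lemma}

\begin{proof}
With $\psi=e^{(n-2)\phi/2}$, the identity is equivalent to $\Delta_g\psi/\psi-\lambda^2e^{2\phi}=V-\lambda^2$. If $n=2$, take $e^{2\phi}=1-\lambda^{-2}V$. If $n\ge3$, put $\psi=1+f$ and $b=4/(n-2)$. The equation becomes
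\[
(b-\lambda^{-2}\Delta_g)f=-\lambda^{-2}V(1+f)-\big[(1+f)^{1+b}-1-(1+b)f\big].
\]
The operator on the left has an inverse on $H^s$ that is bounded uniformly in $\lambda$, and $H^s$ is an algebra. The contraction principle gives $f$, which is smooth by elliptic regularity.
\end{proof}

The next statement is the closing lemma.

\begin{proposition}\label{prop:closing}
Let $r\ge1$ and $s=r+n$. There is $N_0=N_0(n,r)$ with the following property. Suppose that, along a sequence $\lambda\to\infty$, we have $g_\lambda\to g$ and $\lambda^{-2}V_\lambda\to0$ in $C^\infty$. Put $H=-\Delta_{g_\lambda}+V_\lambda-\lambda^2$, and let $w=w_\lambda$ be real and smooth with
\[
\norm w_2=1,\qquad\norm{Hw}_{C^s}\le\lambda^{-N_0}.
\]
Then, for large $\lambda$, there are smooth metrics converging to $g$ in $C^r$ for which $\lambda^2$ is a simple eigenvalue. Its normalized eigenfunction satisfies $\norm{u_\lambda}_p\asymp\norm w_p$ for $1\le p\le\infty$.
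\end{proposition}

\begin{proof}
\emph{Step 1: an exact solution.} Put
\[
\beta=\lambda^{-4n},\qquad \ell=\beta^2,\qquad\mu=\ell^n.
\]
Let $0\le\chi\le1$ equal $1$ within distance $\ell$ of $\{|w|\ge2\beta\}$ and be supported within distance $2\ell$ of this set, with $\norm\chi_{C^k}\le C_k\ell^{-k}$. By \eqref{eq:elliptic}, $\norm w_{C^1}\le C\lambda^n$. Hence $|w|\ge\beta$ on $\supp\chi$.

Let $B=\kappa(\chi+\mu^2)$, where $0<\kappa\le1$ will be fixed below. By the min-max principle, $B^{-1/2}HB^{-1/2}$ has as many negative eigenvalues as $H$, hence $O(\lambda^n)$ of them. So for some $t\in[1,2]$ the point $-t$ is at distance at least $c\lambda^{-n}$ from its spectrum. This means that
\begin{equation}\label{eq:resolvent}
\norm{B^{1/2}(H+tB)^{-1}B^{1/2}}_{L^2\to L^2}\le C\lambda^n.
\end{equation}
Define $f$ by
\begin{equation}\label{eq:f}
(H+tB)f=-Hw-t\kappa\mu^2(1-\chi)w,
\end{equation}
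and assume that $\lambda^{-N_0}\le\kappa\mu^2\beta$. The right side of \eqref{eq:f} is then at most $5\kappa\mu^2\beta$ in absolute value. Since $B\ge\kappa\mu^2$, the bounds \eqref{eq:resolvent} and \eqref{eq:elliptic} give
\[
\norm f_2\le C\lambda^n\beta,\qquad\norm{\chi^{1/2}f}_2\le C\lambda^n\mu\beta,\qquad\norm f_{C^1}\le C\lambda^{2n}\beta.
\]
Each point of $\supp\chi$ is within $2\ell$ of the centre of an $\ell$-ball on which $\chi=1$. Therefore
\[
|f|\le C\big(\ell^{-n/2}\lambda^n\mu+\ell\lambda^{2n}\big)\beta\le\beta/2\qquad\text{on }\supp\chi.
\]
Thus $v=w+f$ satisfies $|v|\ge\beta/2$ on $\supp\chi$. By \eqref{eq:f}, $(H+t\kappa\mu^2)v=t\kappa\chi(\mu^2w-f)$. Consequently
\[
(H+V')v=0,\qquad V'=t\kappa\Big(\mu^2-\chi\,\frac{\mu^2w-f}v\Big)\in C^\infty(M).
\]
Elliptic regularity bounds $w$ and $f$ in $C^s$ by powers of $\lambda$, uniformly in $\kappa\le1$. Hence $\norm{V'}_{C^s}\le\kappa\lambda^{N_1}$, where $N_1$ depends only on $n$ and $s$. We now fix $\kappa=\lambda^{-N_1}$, and then $N_0$ so that $\lambda^{-N_0}\le\kappa\mu^2\beta$. This gives $\norm{V'}_{C^s}\le1$ and $\norm{v-w}_\infty\le C\lambda^{-2n}$.

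\emph{Step 2: simplicity.} Keep $\lambda$ fixed. The nonnegative form $\int|v\nabla u-u\nabla v|^2$ belongs to the operator
\[
Lu=-\dv(v^2\nabla u)+\big(|\nabla v|^2+\dv(v\nabla v)\big)u,
\]
and $Lv=0$. If the form vanishes at $u\in\ker(H+V')$, then $u$ is a multiple of $v$ on an open set, and so everywhere by unique continuation. First-order perturbation theory now shows that $\ker(H+V'+\eps L)=\R v$ for small $\eps>0$. With $\varrho=1+\eps v^2$ we have
\[
\varrho^{-1/2}(H+V'+\eps L)\varrho^{-1/2}=H+V''
\]
for a potential $V''$ that tends to $V'$ in $C^\infty$ as $\eps\to0$. Its kernel is spanned by $\varrho^{1/2}v$. For small $\eps$ we have $\norm{V''}_{C^s}\le2$ and $\norm{\varrho^{1/2}v-w}_\infty\le\lambda^{-n}$.

Finally, apply Lemma \ref{lem:conformal} to $g_\lambda$ and $V_\lambda+V''$. The conformal factors tend to $1$ in $H^s\subset C^r$. By \eqref{eq:elliptic}, $\norm w_1\ge\norm w_\infty^{-1}\ge c\lambda^{-n/2}$, so the error $\lambda^{-n}$ is negligible in every $L^p$ norm.
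\end{proof}

\section{The case $p=\infty$}

\subsection{A family of closed rays with a focus}

\begin{lemma}\label{lem:focus}
The metrics with the following property are dense in $\U$. There are $x_0\in M$, $T>0$ and a nonempty open set $D$ of unit vectors at $x_0$ such that all geodesics $t\mapsto\exp_{x_0}(t\theta)$, $\theta\in D$, are periodic with period $T$.
\end{lemma}

\begin{proof}
Fix $r$. By Proposition \ref{prop:flat} we may start from a $K$-flat geodesic $\gamma$ with $K\ge r+2$. Let $\nu$ be the order of $R=DP(0)$. This is also the order of $P_0$, since a germ of finite order is conjugate to its linear part. Let $T$ be $\nu$ times the length of $\gamma$. By (a) and \eqref{eq:return}, the time-$T$ geodesic flow differs from the identity by a term that vanishes to order $K+1$ along $\gamma$.

Choose $Z_0$ with $R^lZ_0\ne Z_0$ for $0<l<\nu$. Inside a free arc, choose a short interval $[t_1-5\rho,t_1]$ on which $Y(t)R^lZ_0\ne Y(t)Z_0$ for these $l$. Let $(x_0,\theta_0)$ be the position and direction, at $t=t_1$, of the geodesic with data $\delta Z_0$. Put $\Xi(t,\theta)=\exp_{x_0}(t\theta)$. We use the polar coordinates $(t,\theta)$ on the region
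\[
-4\rho\le t\le-\rho,\qquad|\theta-\theta_0|\le4b\delta.
\]
On their $l$-th return to the arc, these geodesics have transverse position $\delta(YR^lZ_0+O(b+\delta))$. For a small fixed $b$ and all small $\delta$, they therefore miss the region on the returns $0<l<\nu$.

In the polar coordinates, the map $\Psi(t,\theta)=\Xi(t+T,\theta)$ equals $\id+O(\delta^{K+1-k})$ in $C^k$ for $k\le K+1$. By the Gauss lemma, both $g$ and $\Psi^*g$ are of the form $dt^2$ plus a $t$-dependent metric in $\theta$. Let $\chi(t)$ equal $1$ for $t\le-3\rho$ and $0$ for $t\ge-2\rho$, and define
\[
\Psi_1=\chi\Psi+(1-\chi)\id,\qquad g_1=(\Psi_1^{-1})^*\big(\chi\Psi^*g+(1-\chi)g\big).
\]
The curves $t\mapsto\Psi_1(t,\theta)$ are unit speed geodesics of $g_1$. Moreover, $g_1=g$ near both ends of the region, and $g_1-g=O(\delta^{K-k})$ in $C^k$.

Let $\chi_1(\theta)$ be a cutoff at scale $\delta$, equal to $1$ for $|\theta-\theta_0|\le2b\delta$ and to $0$ for $|\theta-\theta_0|\ge3b\delta$. The metric $g+\chi_1(g_1-g)$ is within $O(\delta^{K-r})$ of $g$ in $C^r$. For $|\theta-\theta_0|<b\delta$, the curve $\Xi(t,\theta)$, $-\rho\le t\le T-4\rho$, followed by $\Psi_1(\cdot,\theta)$, is a closed geodesic of this metric. It has length $T$ and passes through $x_0$.
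\end{proof}

\subsection{Stationary phase estimates}

\begin{proposition}\label{prop:focus}
Let $g$ have the property in Lemma \ref{lem:focus}, and let $s,N\ge1$. Along a sequence $\lambda\to\infty$ there are metrics $g_\lambda$, potentials $V_\lambda$ and real functions $w$ such that $g_\lambda\to g$ and $\lambda^{-2}V_\lambda\to0$ in $C^\infty$, and
\[
\norm w_2=1,\qquad\norm w_\infty\ge c\lambda^{m/2},\qquad\norm{(-\Delta_{g_\lambda}+V_\lambda-\lambda^2)w}_{C^s}\le\lambda^{-N}.
\]
\end{proposition}

\begin{proof}
The least period takes finitely many values on $D$ and is lower semicontinuous. After shrinking $D$ and changing $T$, we may assume that it always equals $T$. Write $\Xi(t,\theta)=\exp_{x_0}(t\theta)$. Choose an interval $J$ of small negative times that parametrizes a free arc of one of these geodesics, and shrink $D$ about its direction. Then $(t,\theta)$ are coordinates on $\mathcal S=\Xi(J\times D)$, and our geodesics lie in $\mathcal S$ only for $t\in J+T\Z$. We may also assume that they pass through $x_0$ with a direction in $D$ only for $t\in T\Z$. Identify $D$ with $(-3,3)^m$.

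\emph{Step 1: the wave.} Put $\Lambda=(\log\lambda)^2$. Call a family of functions \emph{moderate} if each of its $C^k$ norms is bounded by a power of $\Lambda$. Let $\psi$ be smooth, even and nondecreasing on $[0,\infty)$, with $\psi=0$ on $[0,\frac12]$ and $\psi=1$ on $[1,\infty)$. Set
\[
a(\theta)=\prod_{j=1}^m\alpha(\theta_j),\qquad\alpha=e^{-\Lambda\psi}.
\]
All quotients $\partial^ka/a$ are moderate. Outside $[-1,1]^m$, $a$ and its derivatives are $O(\lambda^{-\infty})$, so cutoffs there cause errors $O(\lambda^{-\infty})$. We cut $a$ off outside $[-2,2]^m$, and the formulas on $\mathcal S$ below are used for $\theta\in[-2,2]^m$.

In normal coordinates at $x_0$, define
\[
f(x)=\lambda^{1+m/2}\int e^{i\lambda x\cdot\xi}a(\xi/|\xi|)\chi_0(|\xi|)\,d\xi,\qquad
u_\zeta=\int\zeta(t)e^{it(\lambda-\sqrt{-\Delta_g})}f\,dt.
\]
Here $\chi_0$ is a cutoff equal to $1$ near $1$, $f$ is cut off to a neighbourhood of $x_0$, and $\zeta\in C_c^\infty(\R)$. Integration by parts gives
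\begin{equation}\label{eq:ibp}
(\Delta_g+\lambda^2)u_\zeta=2i\lambda u_{\zeta'}+u_{\zeta''}.
\end{equation}

We use the standard description of $u_\zeta$ given by the wave parametrix and stationary phase \cite{Duistermaat,DG}. It is a Lagrangian state carried by the lifted rays $\Xi(t,\theta)$, $t\in\supp\zeta$. Up to a constant and Maslov factors, its principal symbol is $\zeta(t)a(\theta)|dt\,d\theta|^{1/2}$. The later terms are $\lambda^{-k}$ times fixed differential operators applied to $\zeta(t)a(\theta)$. The remainders depend on finitely many derivatives of $a$, so the expansion is valid for our moderate amplitude. The full amplitude is bounded, and hence $\norm{u_\zeta}_2\le C$.

Let $\chi(t)$ decrease from $1$ to $0$ in the interior of $J$. Take $\zeta(t)=\chi(t-T)-\chi(t)$ and $u=u_\zeta$. There is no caustic in $\mathcal S$, and only the times $t$ and $t+T$ contribute there. Since $\Xi(t+T,\theta)=\Xi(t,\theta)$, the leading term of $u$ on $\mathcal S$ is
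\[
e^{i\lambda t}j(t,\theta)\,a(\theta)\big(1-\chi(t)+e^{i(\lambda T-\varphi_0)}\chi(t)\big),
\]
where $j$ is smooth and nonvanishing and $\varphi_0$ is a Maslov constant. From now on let $\lambda T\in\varphi_0+2\pi\Z$. The last bracket then equals $1$, and the two leading terms of $u_{\zeta'}$ cancel.

Fix a large $N'$, and write $\equiv$ for equality up to $O(\lambda^{-N'})$ in $C^{s+2}$. Truncating the expansions and using \eqref{eq:ibp}, we obtain on $\mathcal S$
\begin{equation}\label{eq:wkb}
u\equiv u_0:=e^{i\lambda t}ja\,(1+\lambda^{-1}e_0),\qquad(\Delta_g+\lambda^2)u\equiv e\,u_0.
\end{equation}
The functions $e_0$ and $e$ are moderate, and $e$ is supported where $t\in\supp\chi'$. Elsewhere $(\Delta_g+\lambda^2)u\equiv0$.

At the focus the phase is stationary in all the directions $\theta$. Let $B$ be a fixed semiclassical cutoff to a small neighbourhood of $\{x_0\}\times\supp a$, equal to $1$ near this set. Only times near $0$ contribute to $Bu(x_0)$, and $\zeta(0)=1$. Stationary phase in $(t,|\xi|)$ gives
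\[
Bu(x_0)=2\pi\lambda^{m/2}\Big(\int_{S^m}a+o(1)\Big).
\]
Now $a=1$ on a fixed open set, and $B$ is uniformly bounded on $L^\infty$. Thus $\norm u_\infty\ge c\lambda^{m/2}$.

\emph{Step 2: the imaginary part of the error.} The real part of $e$ can be absorbed into a potential. To remove its imaginary part we solve a divergence equation, as in Moser's argument \cite{Moser}. Write $u_0=Ae^{iS}$, with $A>0$ and $dS=\lambda\,dt+O(1)$. Write $A^2\,d\mathrm{vol}_g=a^2\varrho\,dt\,d\theta$. Then $\varrho$ and $1/\varrho$ are moderate. Put $F=\varrho\operatorname{Im}e$. Since $\int\bar u\,\Delta_gu$ is real, \eqref{eq:wkb} gives
\[
\int a^2F\,dt\,d\theta=O(\lambda^{-N'}).
\]
Let $F_0=\int F\,dt$. Let $F_j$ be the average of $F_{j-1}$ over $\theta_j\in[-2,2]$ with weight $\alpha(\theta_j)^2$. Then $F_m$ is a constant of size $O(\lambda^{-N'})$. Take $\beta(t)$ of integral $1$, supported in the interior of $J$, and define
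\[
X_0=\int_{-\infty}^t(F-\beta F_0)\,dt',\qquad
X_j=\frac{\beta(t)}{\alpha(\theta_j)^2}\int_{-2}^{\theta_j}\alpha^2\,(F_{j-1}-F_j)\,d\theta_j'.
\]
The last integral also equals minus the integral from $\theta_j$ to $2$. Since $\alpha$ is nonincreasing in $|\theta_j|$, one of these two expressions shows that $|X_j|\le C\norm F_\infty$. Derivatives in the other variables are bounded in the same way, and derivatives in $\theta_j$ follow from the differential equation for $X_j$. So the vector field $X=\varrho^{-1}(X_0,\dots,X_m)$ is moderate. The sum telescopes:
\begin{equation}\label{eq:div}
A^{-2}\dv_g(A^2X)=\operatorname{Im}e-\beta F_m/\varrho.
\end{equation}
Now cut off $X$ and $e$ outside $[-1,1]^m$, so that they have compact support in $\mathcal S$.

\emph{Step 3: the metric.} Put $v=\nabla_gS$ and $v_1=v-X$. Define the inverse metric
\[
g_\lambda^{-1}=\frac{v_1\otimes v_1}{dS(v_1)}+b\Big(g^{-1}-\frac{v\otimes v}{dS(v)}\Big),\qquad b=\Big(\frac{dS(v)}{dS(v_1)}\Big)^{1/m}.
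\]
Then $g_\lambda$ has the same volume density as $g$, it equals $g$ where $X=0$, and $\nabla_{g_\lambda}S=v-X$. As $|v|\asymp\lambda$, the tensor $\lambda(g_\lambda-g)$ is moderate. For any metric, $\operatorname{Im}(\bar u_0\Delta u_0)=\dv(A^2\nabla S)$. Therefore
\[
(\Delta_{g_\lambda}-\Delta_g)u_0=\big(V_1-iA^{-2}\dv_g(A^2X)\big)u_0,
\]
where $V_1$ is real and supported in $\mathcal S$, and $\lambda^{-1}V_1$ is moderate. With $V_\lambda=V_1+\operatorname{Re}e$, the relations \eqref{eq:wkb} and \eqref{eq:div} yield
\[
\norm{(-\Delta_{g_\lambda}+V_\lambda-\lambda^2)u}_{C^s}\le C\lambda^{s+2-N'}.
\]
The operator is real. One of $\operatorname{Re}u$ and $\operatorname{Im}u$ has sup norm at least $c\lambda^{m/2}$. Its $L^2$ norm is at most $C$, and at least $c\lambda^{-1/2}$ by \eqref{eq:elliptic}. Normalize it and take $N'=N+s+3$.
\end{proof}

\subsection{The generic lower bound}

\begin{proof}[Proof of Theorem \ref{thm:sup}]
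After increasing $\vartheta$ for large $\lambda$, we may assume that it is continuous. Let $\mathcal O_k$ be the set of $g\in\U$ that have a simple eigenvalue $\lambda^2$ with $\lambda>k$ and $\norm{u_\lambda}_\infty>\vartheta(\lambda)\lambda^{m/2}$. Simple eigenvalues and their eigenfunctions vary continuously with the metric, so $\mathcal O_k$ is open.

Fix $r$ and a metric $g$ as in Lemma \ref{lem:focus}. Propositions \ref{prop:focus} and \ref{prop:closing} give metrics converging to $g$ in $C^r$, with simple eigenvalues $\lambda^2\to\infty$ and $\norm{u_\lambda}_\infty\ge c\lambda^{m/2}$. The constant $c$ does not depend on $\lambda$, so these metrics eventually lie in $\mathcal O_k$. Hence $\mathcal O_k$ is dense in $\U$, and the theorem holds on $\bigcap_k\mathcal O_k$.
\end{proof}

\section{Eigenvalue clusters near a flat geodesic}\label{sec:clusters}

In this section $\gamma$ is a $K$-flat geodesic of $g$, viewed as a curve in the unit cosphere bundle. We write $\Gamma$ for the cone over $\gamma$, and $d$ for the distance to $\gamma$ in $T^*M$.

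\subsection{A periodic model}

\begin{lemma}\label{lem:model}
There are $T>0$ and a self-adjoint classical pseudodifferential operator $Q$ of order one, with principal symbol $q>0$, that have the following properties. Near $\gamma$ we have $q=|\xi|_g+O(d^{K+2})$. On a conic neighbourhood of $\Gamma$, the flow of $q$ is $T$-periodic and $e^{iTQ}=I$ microlocally. The Poincar\'e map of $\gamma$ on $\{q=1\}$ is $P_0$.
\end{lemma}

\begin{proof}
A generating function shows that $P^{-1}P_0$ is the time-one map of a time-dependent Hamiltonian $G_t=O(|z|^{K+2})$. Reparametrize time so that $G_t$ is supported in $0<t<t_0$. If $\varphi_t$ is the flow of \eqref{eq:a}, then adding $G_t\circ\varphi_t^{-1}$ to $a$ changes the Poincar\'e map to $P_0$. Cut this term off to small $|z|$. The modified cosphere bundle is still fibrewise star-shaped, and we let $q$ be the function homogeneous of degree one that equals $1$ on it. By \eqref{eq:return}, the $\nu$-th return time is a constant $T$. So the flow of $q$ is $T$-periodic on an invariant conic neighbourhood of $\Gamma$.

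The rest is the argument of \cite{Weinstein,CdV}, carried out on that neighbourhood. Let $Q$ be any self-adjoint quantization of $q$. The Fourier integral operator $e^{iTQ}$ has the identity as its canonical relation there, so it is microlocally pseudodifferential. It is unitary and commutes with $Q$. Hence, near $\Gamma$, its principal symbol is $e^{ib_0}$ with $b_0$ real and invariant under the flow. Subtract from $Q$ a self-adjoint operator with principal symbol $b_0/T$ on a smaller invariant cone. By Duhamel's formula and Egorov's theorem, the principal symbol of $e^{iTQ}$ becomes $1$.

Suppose next that $e^{iTQ}-I$ has order $-j\le-1$ on that cone. For the same reasons its principal symbol is $ib_j$, with $b_j$ real and invariant. Subtracting a quantization of $b_j/T$ lowers the order by one. An asymptotic sum of these corrections, on a fixed smaller cone, finishes the proof.
\end{proof}

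Let $\mathcal I$ be the set of classical semiclassical operators whose full symbols $\sum h^jr_j$ satisfy $r_j=O(d^{K-2j})$ for $2j<K$. The formulas of the symbol calculus show that $\mathcal I$ is independent of coordinates and is a two-sided ideal closed under adjoints. If $0<\eps<1/2$, its elements have norm $O(h^{\eps K})$ on functions microlocalized to $\{d\le Ch^\eps\}$.

\begin{lemma}\label{lem:conjugation}
There are potentials $V_1,\dots,V_K$ and a compactly microlocalized semiclassical operator $F$, elliptic on $\gamma$, such that
\[
F^*\Big(-h^2\Delta_g-1+\sum_{j=1}^Kh^jV_j\Big)F-(hQ-1)\in\mathcal I.
\]
\end{lemma}

\begin{proof}
We work microlocally near $\gamma$ and quantize real symbols by self-adjoint operators. Begin with $F=\Op((1+q)^{-1/2})$ and no potentials. The difference then lies in $\mathcal I$ up to an operator of order $h$.

Suppose that, modulo $\mathcal I$, the difference is $h^j\Op(e)+O(h^{j+1})$ with $j\ge1$. By self-adjointness we may take $e$ real. Let a bar denote the average over the $T$-periodic flow on $\{q=1\}$. On the Poincar\'e section, $\bar e$ is invariant under $P_0$, and
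\[
T\overline V=\sum_{l=0}^{\nu-1}(\mathcal RV)\circ P_0^l+O(|z|^{K+1}).
\]
By (b), we can choose $V_j$ with $\mathcal RV_j=-2T\bar e/\nu+O(|z|^{K+1})$. Then $e+V_j/2$ has average $O(d^{K+1})$ on $\{q=1\}$. A function with zero average is a derivative along the periodic flow. Hence there are real symbols $b$ and $c$ with
\[
e+\frac{V_j}{1+q}=\{q,b\}+c\,(q-1)+O(d^{K+1}).
\]
Add the potential $h^jV_j$, and replace $F$ by
\[
F\,e^{-ih^{j-1}\Op(b)}\big(1-\tfrac12h^j\Op(c)\big).
\]
The modulus of the principal symbol of $F$ is unchanged. The two new factors contribute $-h^j\{q,b\}$ and $-h^jc\,(q-1)$ to the difference, which is now $O(h^{j+1})$ modulo $\mathcal I$. After $K$ steps it lies in $\mathcal I$.
\end{proof}

\subsection{The size of a cluster}

\begin{proposition}\label{prop:cluster}
Let $0<\eps<1/4$ and $N\ge1$, and suppose that $\eps K\ge2N+3n+2$. Along a sequence $\lambda\to\infty$ there are potentials $V_\lambda$, of size $O(\lambda)$ in every $C^k$ norm, with the following property. Let $\E$ be the real spectral subspace of $H=-\Delta_g+V_\lambda-\lambda^2$ for the interval $[-\lambda^{-N},\lambda^{-N}]$. Then
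\begin{enumerate}
\item[(i)] $\dim\E\ge c\lambda^{m(1-2\eps)}$;
\item[(ii)] some unit vector in $\E$ has $L^2$ norm $O(\lambda^{-N})$ outside a set of volume $O(\lambda^{-m(1/2-\eps)})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ be large. With semiclassical parameter $1/\mu$, let $X$ quantize a cutoff in $S_\eps$ to the part of $\{1\le q\le2\}$ that lies within $\mu^{-\eps}$ of $\Gamma$. Since $\Gamma$ has codimension $2m$, we have $\norm X\le C$ and $\norm X_{\HS}^2\ge c\mu^{n-2m\eps}$. For $\lambda\in(2\pi/T)\Z$, put
\[
U_\lambda=\frac1T\int_0^Te^{it(Q-\lambda)}X\,dt.
\]
Parseval's identity gives $\sum_\lambda\norm{U_\lambda}^2_{\HS}=\norm X_{\HS}^2$. Up to $O(\mu^{-\infty})$, the range of $X$ lies in the spectral subspace of $Q$ for $[3\mu/4,9\mu/4]$. Since $|\int_0^Te^{itx}dt|\le2/|x|$, the values $\lambda\notin[\mu/2,3\mu]$ contribute only $O(\mu^{-1})\norm X_{\HS}^2$. So there is $\lambda\asymp\mu$ for which $U=U_\lambda$ satisfies
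\[
\norm U_{\HS}^2\ge c\lambda^{m(1-2\eps)},\qquad\norm U\le C.
\]

Set $h=1/\lambda$ and $V_\lambda=\lambda^2\sum h^jV_j$. By Lemma \ref{lem:model},
\[
(Q-\lambda)U=(iT)^{-1}(e^{iTQ}-I)X=O(\lambda^{-\infty}).
\]
This estimate and Egorov's theorem show that the range of $U$ is microlocalized to $\{d\le Ch^\eps\}$. There $F$ and $F^*$ are elliptic, so Lemma \ref{lem:conjugation} gives
\[
\norm{FU}_{\HS}^2\ge c\lambda^{m(1-2\eps)},\qquad\norm{HFU}_{\HS}\le C\lambda^{2+n-\eps K}\le C\lambda^{-2N-2n}.
\]
If $\Pi$ is the spectral projection onto $\E\otimes\mathbb C$, it follows that
\begin{equation}\label{eq:projection}
\norm{(1-\Pi)FU}_{\HS}\le C\lambda^{-N-2n}.
\end{equation}
Since $\norm{\Pi FU}_{\HS}^2\le C\dim\E$, this proves (i).

For (ii), note that $\dim\E\le C\lambda^n$, and therefore $\norm{FU}\ge c\lambda^{-n/2}$. Split $X$ into $O(\lambda^n)$ pieces with symbols in $S_{1/2-\eps}$, each supported in a ball of radius $h^{1/2-\eps}$. One of the corresponding pieces $U'$ of $U$ has $\norm{FU'}\ge c\lambda^{-2n}$. The proof of \eqref{eq:projection} applies to $U'$ as well. By Egorov's theorem, $FU'$ is $O(\lambda^{-\infty})$ outside a tube of radius $Ch^{1/2-\eps}$ about the projection of one closed orbit. Choose a unit vector $f$ with $\norm{FU'f}_2\ge c\lambda^{-2n}$, and normalize the larger of the real and imaginary parts of $\Pi FU'f$.
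\end{proof}

\section{The case $1\le p\le\infty$}

\begin{lemma}\label{lem:interval}
Let $\E$ be as in Proposition \ref{prop:cluster}, with $N\ge2n$. Let $1\le p\le\infty$ and $0\le\theta\le1$. For large $\lambda$ there is a unit vector $w\in\E$ with
\[
\left|\frac{\log\norm w_p}{\log\lambda}-\theta\sigma(p)\right|\le n\eps.
\]
\end{lemma}

\begin{proof}
The space $\E$ is invariant under $H$. By elliptic regularity its unit vectors satisfy
\begin{equation}\label{eq:Hw}
\norm{Hw}_{C^k}\le C_k\lambda^{k+n-N}.
\end{equation}
They are localized to frequencies $O(\lambda)$ and satisfy $\norm{(\Delta_g+\lambda^2)w}_2\le C\lambda$. For such functions $\norm w_\infty\le C\lambda^{m/2}$ \cite{KTZ}. Thus, if $(e_j)$ is an orthonormal basis of $\E$, then $\sum e_j(x)^2\le C\lambda^m$ for every $x$. We exhibit three unit vectors.

First take a standard Gaussian combination of the $e_j$, as in \cite{BL}. With probability tending to $1$, its squared $L^2$ norm is at least $\frac12\dim\E$, and it is $O((\lambda^m\log\lambda)^{1/2})$ on a $c/\lambda$-net of $O(\lambda^n)$ points. The gradient bound in \eqref{eq:elliptic}, with $p=\infty$, extends this estimate to $M$. After normalization,
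\[
\norm{w_1}_\infty\le C\lambda^{m\eps}(\log\lambda)^{1/2},\qquad\norm{w_1}_1\ge\norm{w_1}_\infty^{-1}.
\]
So the exponent of $w_1$ is within $m\eps+o(1)$ of $0$ for every $p$.

Next choose $x$ with $\sum e_j(x)^2\ge\dim\E/\operatorname{Vol}(M)$, and let $w_2$ be the normalization of $\sum e_j(x)e_j$. Then $w_2(x)\ge c\lambda^{m/2-m\eps}$. By \eqref{eq:elliptic}, $\norm{w_2}_p\ge c\lambda^{\sigma(p)-m\eps}$ for $p\ge p_n$.

Finally, let $w_3$ be the vector in Proposition \ref{prop:cluster}(ii). H\"older's inequality gives $\norm{w_3}_p\ge c\lambda^{\sigma(p)-m\eps}$ for $2\le p\le p_n$, and $\norm{w_3}_p\le C\lambda^{\sigma(p)+m\eps}$ for $1\le p\le2$.

The unit sphere of $\E$ is connected, so the intermediate value theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponents}]
(i) For $p\ge2$, H\"older's inequality and Sogge's theorem \cite{Sogge} give $c\le\norm{u_\lambda}_p\le C\lambda^{\sigma(p)}$. For $p<2$, interpolating $L^2$ between $L^p$ and $L^{p_n}$ gives $c\lambda^{\sigma(p)}\le\norm{u_\lambda}_p\le C$. So $E^p(M,g)$ lies in the stated interval for every metric.

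For rational $1/p,\theta\in[0,1]$ and $k\ge2$, let $\mathcal O_{p,\theta,k}$ be the set of $g\in\U$ that have a simple eigenvalue $\lambda^2$ with
\[
\lambda>k,\qquad\left|\frac{\log\norm{u_\lambda}_p}{\log\lambda}-\theta\sigma(p)\right|<\frac1k.
\]
This set is open. To see that it is dense, fix $r$ and take $\eps=1/(4nk)$ and $N=N_0(n,r)+r+2n+1$. Then take $K$ as in Proposition \ref{prop:cluster}. By Proposition \ref{prop:flat}, it suffices to approximate a metric with a $K$-flat geodesic. For such a metric, Lemma \ref{lem:interval} provides functions $w$, and by \eqref{eq:Hw} they satisfy the hypothesis of Proposition \ref{prop:closing}. That proposition gives metrics in $\mathcal O_{p,\theta,k}$ that converge to the given one in $C^r$.

Let $g$ belong to all the sets $\mathcal O_{p,\theta,k}$. For $p\le p'$, \eqref{eq:elliptic} and interpolation give
\[
c\norm{u_\lambda}_p\le\norm{u_\lambda}_{p'}\le C\lambda^{n(1/p-1/p')}\norm{u_\lambda}_p.
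\]
Approximating $1/p$ and $\theta$ by rationals and letting $k\to\infty$, we conclude that $\theta\sigma(p)\in E^p(M,g)$ for all $1\le p\le\infty$ and $0\le\theta\le1$.

(ii) Let $\mathcal O'_k$ be the set of $g\in\U$ such that, for some $\lambda>k$, the interval $(\lambda-\lambda^{-1},\lambda+\lambda^{-1})$ contains more than $\lambda^{m-1/k}$ frequencies. It is open because each frequency is continuous in $g$.

Take $\eps=1/(4nk)$ and $N=1$, and let $g$ have a $K$-flat geodesic with $K$ as in Proposition \ref{prop:cluster}. Apply Lemma \ref{lem:conformal} to $V_\lambda$. This gives metrics $\tilde g=e^{2\phi}g$ that converge to $g$ in any prescribed $C^r$ norm and satisfy
\[
\norm{(\Delta_{\tilde g}+\lambda^2)f}_2\le C\lambda^{-1}\norm f_2\qquad\text{for all }f\in e^{-(n-2)\phi/2}\E.
\]
By the spectral theorem, $\tilde g$ has at least $\dim\E\ge c\lambda^{m-1/(2k)}$ frequencies within $O(\lambda^{-2})$ of $\lambda$. Hence $\tilde g\in\mathcal O_k'$ for large $\lambda$. By Proposition \ref{prop:flat}, $\mathcal O'_k$ is dense in $\U$, and (ii) holds on $\bigcap_k\mathcal O'_k$.
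\end{proof}

\end{document}
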